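\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\def\R{\mathbb R}
\def\N{\mathcal N}
\def\S{\mathcal S}
\def\eps{\varepsilon}
\def\ds{\,\mathrm ds}
\def\diam{\operatorname{diam}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{Blow-up of the curvature in the network flow -- Rates and models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We determine the size of the curvature at the first singular time $T$ of the motion by curvature of an arbitrary regular planar network, with no assumption on the multiplicity of its tangent flows. If some region vanishes at time $T$, the maximum of the curvature is comparable to $D(t)/(T-t)$, where $D(t)$ is the largest diameter of a vanishing region. As a consequence, the Type-I conjecture holds unless three regions vanish at the same point and time, hence for an open and dense set of initial networks. It also holds whenever the tangent flows have unit multiplicity. Finally, we show that every Type-II singularity is modeled on one of two explicit translating solutions, whose speed is fixed by an eigenvalue attached to the tangent flow.
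\end{abstract}

\section{Introduction}

Singularities of the mean curvature flow are sorted by the rate at which the curvature blows up. For a curve with curvature $\kappa$ and singular time $T$, one speaks of {\em Type-I} if $(T-t)\max\kappa^2$ stays bounded and of {\em Type-II} otherwise. Closed embedded plane curves only have singularities of the first kind~\cite{GH,Gr}, while immersed ones can form Type-II cusps, modeled on the grim reaper~\cite{Al,An}.

\medskip

The {\em network flow} is the same evolution for a finite union of curves meeting in threes at angles of $120$ degrees. Global weak solutions exist~\cite{Br,KT}. Smooth solutions exist and are unique for a short time~\cite{BR,GMP,MNPS}, and they can be restarted from suitable singular configurations~\cite{INS,LMPS}. The study of their singularities began in~\cite{MNT} and is surveyed in~\cite{MNPS}. Most of it is conditional on the following statement, known for networks with at most two triple junctions~\cite{MNP2}.

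\medskip
\textbf{Multiplicity--One Conjecture (M1)}. All tangent flows have unit multiplicity.
\medskip

Assuming \textbf{M1}, Mantegazza, Novaga and Pluda~\cite{MNP} proved that the curvature of a tree stays bounded when its curves collapse, a phenomenon they call a {\em Type-0} singularity. If instead a region vanishes, the curvature must blow up, and much less is known. Convex symmetric lenses shrink self--similarly~\cite{lens}, and compact nondegenerate blow-ups are unique~\cite{PP}. For general networks we know of no upper bound on the curvature, even under \textbf{M1}. The behavior expected in the open problems of~\cite{MNPS} is the following.

\medskip
\textbf{Type-I Conjecture}. Every flow of regular networks satisfies $\max\kappa^2\le C/(T-t)$.
\medskip

Our main result gives the rate for every network, unconditionally. We call a region {\em vanishing} if its area tends to zero as $t\to T$.

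\begin{thm}\label{main}
Let $\N_t$, $t\in[0,T)$, $T<+\infty$, be a motion by curvature of regular networks. If no region vanishes, the curvature is bounded as $t\to T$. Otherwise, every vanishing region shrinks to a point and, if $D(t)$ is the largest of their diameters, there are $C,\eps>0$ such that
\begin{equation}\label{law}
\frac1C\,\frac{D(t)}{T-t}\le\max_{\N_t}|\kappa|\le C\,\frac{D(t)}{T-t}\,,\qquad D(t)\le C(T-t)^\eps\,,
\end{equation}
for all $t\in[T/2,T)$.
\end{thm}

The area of a vanishing region is a constant multiple of $T-t$. Hence the Type-I bound holds if and only if $\diam^2/\mathrm{area}$ stays bounded for all vanishing regions. This criterion can be checked in the following cases.

\begin{cor}\label{typeI}
The bound $\max\kappa^2\le C/(T-t)$ holds for $t\in[T/2,T)$ if all tangent flows at time $T$ have unit multiplicity. It also holds if at most two regions vanish at any one point. In particular, it holds for an open and dense set of initial regular networks.
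\end{cor}

We then describe everything that can happen if the Type-I bound fails. The {\em grim reaper} and the {\em translating triod} are
\begin{align*}
\mathcal G&=\bigl\{x=\log\cos y,\ |y|<\tfrac\pi2\bigr\}\,,\\
\mathcal Y&=\bigl\{x=\log\cos(|y|+\tfrac\pi6)-\log\cos\tfrac\pi6,\ |y|<\tfrac\pi3\bigr\}\cup\{y=0,\ x\ge0\}\,.
\end{align*}
Both move by curvature, translating with velocity $(-1,0)$. For $a\ge0$, let $\mu(a)\geq1$ be the first Dirichlet eigenvalue of $h\mapsto-h''+xh'$ in $L^2((a,+\infty),e^{-x^2/2}\mathrm dx)$.

\begin{thm}\label{typeII}
Let $t_i\to T$, let $p_i$ be a maximum point of $|\kappa|$ on $\N_{t_i}$ and suppose that $(T-t_i)\kappa^2(p_i,t_i)\to+\infty$. Up to a subsequence, $p_i\to p_0$ and there is a region $E$ vanishing at $p_0$, with three or four corners, such that, setting $d_i=|p_i-p_0|$, the following hold.
\begin{itemize}
\item In the tangent flow at $p_0$ at the scales $d_i$, the region $E$ collapses onto a halfline $\{xe: x\ge a\}$ of multiplicity two, where $|e|=1$ and $a>0$.
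\item With $V_i=\dfrac{d_i}{\mu(a)(T-t_i)}$, the flows $V_i(\N_{t_i+t/V_i^2}-p_i)$ converge, up to a rigid motion, to the flow of $\mathcal G$ if $E$ has three corners and to that of $\mathcal Y$ if it has four.
\end{itemize}
If $E$ collapses onto a halfline with the same $a$ in every tangent flow at $p_0$, then $\diam E_t=(T-t)^{1/\mu(a)+o(1)}$.
\end{thm}

We do not construct Type-II singularities here, and we neither prove nor use the uniqueness of tangent flows. Degenerate shrinkers of higher multiplicity do exist~\cite{CL}, so the situation of Theorem~\ref{typeII} has to be analyzed dynamically.

\medskip

We outline the proof. In Section~\ref{sec:est} we prove an $\eps$--regularity theorem that holds with any multiplicity and with arbitrarily short curves. It uses the junction identities of~\cite{MNP} and the usual selection of points of high curvature~\cite{Ec,Wh}, iterated backward in time. In Section~\ref{sec:tan} we use it to see that multiplicity can only come from thin faces along halflines. The gap between two sheets is treated with the Harnack inequality, as is done for surfaces in~\cite{BK,LW}. Section~\ref{sec:sing} contains the main argument. The area of a thin region, as a function of the distance from the singular point, approximately solves the heat equation, and this determines its profile. The link between an eigenvalue and a Type-II rate is familiar from~\cite{AV}. To control the tip of the region we use Neves' combination of the Lagrangian angle and a primitive of the Liouville form~\cite{Ne}, applied to networks in~\cite{INS}. The point is that this function has no period around a region exactly when the region vanishes at time $T$. One application of the maximum principle to it gives the equation of translating solutions.

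\section{Preliminaries}

\subsection{Notation}

A {\em regular network} is a connected union of finitely many embedded regular curves, its {\em edges}, that meet only at triple junctions with angles of $120$ degrees. Its end--points, if any, lie on the boundary of a smooth, bounded, convex open set that contains the rest of the network. We leave aside the case of a single closed curve. The components of the complement are the {\em faces}, and the bounded faces are the {\em regions}. A face has a {\em corner} of angle $2\pi/3$ each time its boundary passes through a junction.

Points of the plane are written $p=(x,y)$, and $Q_r(p,t)=B_r(p)\times(t-r^2,t]$. On an oriented edge, $s$ is the arclength, $\tau$ the unit tangent, $\nu$ its counterclockwise rotation and $\tau_s=\kappa\nu$. At a junction the edges are oriented outward. We write $f\lesssim g$ for $f\le Cg$, $f\asymp g$ if also $g\lesssim f$, and $f_i\ll g_i$ for $f_i/g_i\to0$. We pass to subsequences without relabeling.

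\subsection{Motion by curvature of networks}

Throughout, $\N_t$ is a flow of regular networks with normal velocity $\kappa$ and fixed end--points, smooth for $t\in(0,T)$, and
$$\lambda=\lambda(t)=\sqrt{2(T-t)}\,.$$
With $\partial_t$ taken along the normal motion, $\kappa_t=\kappa_{ss}+\kappa^3$ and $\partial_t\mathrm ds=-\kappa^2\mathrm ds$. At a junction, let $\zeta^i$ be the component of its velocity along $\tau^i$, and let a dot denote the time derivative following the junction. Then $|\zeta^i|\le C\max_j|\kappa^j|$, the quantity $\kappa^i_s+\zeta^i\kappa^i$ does not depend on $i$, and
\begin{equation}\label{junction}
\sum_i\kappa^i=\sum_i\zeta^i=0\,,\qquad 3\sum_i\zeta^i\kappa^i\dot\kappa^i=\frac{\mathrm d}{\mathrm dt}\sum_i\zeta^i(\kappa^i)^2\,,
\end{equation}
see~\cite[Lemma~4.1]{MNP}. A {\em Jacobi field} is a function $f$ that changes sign with the orientation, solves $f_t=f_{ss}+\kappa^2f$, and at each junction has $\sum_if^i=0$ and $f^i_s+\zeta^if^i$ independent of $i$. The curvature is a Jacobi field. By direct computation, so is $2(t_0-t)\kappa+\langle p-p_0,\nu\rangle$ for any $(p_0,t_0)$.

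A function on the network is {\em admissible} if it is continuous, smooth on the edges, and $\sum_if_s^i=0$ at the junctions. At a junction where such a function has a maximum, all the $f^i_s$ vanish, so the weak maximum principle for $\partial_t-\partial_s^2$ holds. A smooth function $F(p,t)$ is admissible, with $(\partial_t-\partial_s^2)F=F_t-D^2F(\tau,\tau)$. Taking $F=|p-p_0|^2+2t$ shows that the network cannot enter a disc shrinking by curvature.

By Gauss--Bonnet, a region with $n$ corners has $\oint\kappa\ds=(6-n)\pi/3$, and this is the rate at which its area decreases. Thus a vanishing region $E$ has $n\le5$ and
\begin{equation}\label{area}
|E_t|=(6-n)\pi\lambda^2/6\,,
\end{equation}
while the other regions have area bounded below.

We shall work near a given point, which we take as the origin. If it is an end--point, we add to the network its image under $p\mapsto-p$, which gives a smooth flow near the origin. In either case there is a ball $B_{r_0}$ in which:
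\begin{itemize}
\item[(L1)] there are no end--points, there are at most $N$ junctions, and the length in any ball of radius $r$ is at most $\Lambda r$ (see~\cite[Section~8]{MNPS});
\item[(L2)] every loop encloses only vanishing regions, which have at most five corners.
\end{itemize}
For a cutoff function $\varphi$ we have
\begin{equation}\label{energy}
\frac{\mathrm d}{\mathrm dt}\int\varphi\ds=-\int\kappa^2\varphi\ds-\int D^2\varphi(\tau,\tau)\ds\,,\qquad\text{hence}\qquad\iint_{Q_r}\kappa^2\ds\,\mathrm dt\le Cr\,.
\end{equation}

\subsection{Monotonicity formula and local regularity}

Fix a cutoff $\chi$ supported in $B_{r_0}$ and equal to one on $B_{r_0/2}$. For $p_0\in B_{r_0/4}$ and $t_0\le T$ put
$$\Theta(p_0,t_0;\rho)=\int_{\N_{t_0-\rho^2/2}}\chi\,\frac{e^{-|p-p_0|^2/2\rho^2}}{\sqrt{2\pi}\,\rho}\ds\,.$$
This is bounded, and Huisken's formula~\cite{Hu},~\cite[Section~7]{MNPS} reads
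\begin{equation}\label{mono}
\rho\,\partial_\rho\Theta=\frac1{\sqrt{2\pi}}\int_{(\N_{t_0-\rho^2/2}-p_0)/\rho}\chi\,\bigl(\kappa+\langle p,\nu\rangle\bigr)^2e^{-|p|^2/2}\ds+O(\rho)\,.
\end{equation}
We use the following form of~\cite[Theorem~1.3]{INS}.

\begin{thm}\label{INS}
If $\Theta(p,t;\rho)\le1.51$ for all $(p,t)\in Q_r(p_0,t_0)$ and $\rho\le r$, with $r$ small, then $|\kappa|\le C/r$ in $Q_{r/2}(p_0,t_0)$.
\end{thm}

Only the inequalities $3/2<1.51<\sqrt{2\pi/e}$ matter here.

\section{Estimates on geometric quantities}\label{sec:est}

The results of this section apply to any rescaling of the flow in $B_{r_0}$. The constants depend on $N$ and $\Lambda$, but not on the lengths of the edges.

\begin{lem}\label{H1}
Suppose that $|\kappa|\le2$ in $Q_1$.
\begin{itemize}
\item[(i)] There is $r_1>0$ such that no ball of radius $r_1$ in $B_1$ contains a loop.
\item[(ii)] If $f$ is a bounded Jacobi field and $\varphi$ is a cutoff in $B_1$, then
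$$\frac{\mathrm d}{\mathrm dt}\int f^2\varphi^2\ds\le-\int f_s^2\varphi^2\ds+C\,,$$
where $C$ also depends on $\varphi$ and $\sup|f|$.
\item[(iii)] $\int_{B_{1/2}}\kappa_s^2\ds\le C$ for $t\in[-1/4,0]$.
\end{itemize}
\end{lem}

\begin{proof}
By (L2), a loop encloses a region with $\oint\kappa\ds\ge\pi/3$. Its perimeter is then at least $\pi/6$, and (i) follows from (L1).

For (ii) we integrate by parts. A junction contributes $-\varphi^2\sum_i(2f^if_s^i+\zeta^i(f^i)^2)=\varphi^2\sum_i\zeta^i(f^i)^2$, which is bounded.

For (iii), let $\varphi$ be supported in a ball of radius $r_1$ inside $B_{3/4}$. From $\partial_t\kappa_s=\kappa_{sss}+4\kappa^2\kappa_s$ we get
$$\frac{\mathrm d}{\mathrm dt}\int\kappa_s^2\varphi^2\ds\le-\int\kappa_{ss}^2\varphi^2\ds+C\int_{B_{3/4}}\kappa_s^2\ds-\sum_{\text{junctions}}\varphi^2\sum_i\bigl(2\kappa^i_s\kappa^i_{ss}+\zeta^i(\kappa_s^i)^2\bigr)\,.$$
At a junction put $u=\kappa_s^i+\zeta^i\kappa^i$ and substitute $\kappa_{ss}=\dot\kappa-\kappa^3-\zeta\kappa_s$. By~\eqref{junction} the inner sum equals
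$$-2\sum\zeta\kappa\dot\kappa-2\sum\kappa^3\kappa_s-\sum\zeta(u-\zeta\kappa)^2=-\frac23\frac{\mathrm d}{\mathrm dt}\sum\zeta\kappa^2+O(1+|u|)\,.$$
By (i) and (L1), a simple path joins the junction to a point where $\varphi=0$. Along it, $\kappa_s$ jumps by at most $C$ at each junction. Hence
$$\varphi^2|u|\le C+\int\bigl(\varphi^2|\kappa_{ss}|+C\varphi|\kappa_s|\bigr)\ds\,.$$
It follows that $\int\kappa_s^2\varphi^2\ds-\frac23\sum\varphi^2\sum_i\zeta^i(\kappa^i)^2$ has time derivative at most $C+C\int_{B_{3/4}}\kappa_s^2\ds$. By (ii), the time integral of this bound is at most $C$, and there is a time in $(-1,-1/2)$ at which the bound itself is at most $C$. We integrate from that time.
\end{proof}

\begin{lem}\label{walk}
Under the same assumption, let $f$ be a function on $\N_t\cap B_{1/2}$ that changes sign with the orientation, has $\sum_if^i=0$ at the junctions, and has $C^{1/2}$--seminorm at most $K$ on every arc of an edge. If $|f|\ge b>0$ at a point of $B_{1/4}$, then $|f|\ge c$ on an arc of length $c$ of some edge, where $c>0$ depends on $b$ and $K$.
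\end{lem}

\begin{proof}
Walk from that point for a length $l<r_1$, choosing at each junction the continuation with the larger $|f|$. We meet at most $N$ junctions and lose at most a factor $2$ at each. So $|f|\ge2^{-N}b-(N+1)K\sqrt l$ along the path. Take $l$ small and choose the longest arc of the path.
\end{proof}

\begin{thm}\label{epsreg}
There is $\eps_0>0$ with the following property. Suppose that in $Q_r$ either
\begin{itemize}
\item[(a)] $|\int_\gamma\kappa\ds|\le\eps_0$ for every arc $\gamma$ of an edge with length at most $r$, or
\item[(b)] $\iint_{Q_r}\kappa^2\ds\,\mathrm dt\le\eps_0r$.
\end{itemize}
Then $|\kappa|\le16/r$ in $Q_{r/2}$.
\end{thm}

\begin{proof}
Let $r=1$. Call a space--time point $z$ of the flow a {\em peak} of size $\rho$ if $|\kappa(z)|=1/\rho$ and $|\kappa|\le2/\rho$ in $Q_\rho(z)$. If $|\kappa(z')|=1/\rho'$ and $Q_{2\rho'}(z')\Subset B_1\times(-1,0]$, there is a peak with $\rho\le\rho'$ and $Q_\rho(z)\subseteq Q_{2\rho'}(z')$. To find it, move repeatedly to a point where the curvature has more than doubled; the process stops because the flow is smooth.

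At a peak $z=(p,t)$, Lemmas~\ref{H1}(iii) and~\ref{walk} give an arc of length $c\rho$ on which $|\kappa|\ge c/\rho$. Then, by Lemma~\ref{H1}(ii), with a smaller $c$,
\begin{equation}\label{cost}
\int_{\N_{t'}\cap B_\rho(p)}\kappa^2\ds\ge c/\rho\qquad\text{for all }t'\in[t-c\rho^2,t]\,.
\end{equation}

If the conclusion fails, there is a peak $z_1\in Q_{3/4}$ with $\rho_1<1/16$, and the arc just found contradicts (a).

Assume (b). Given a peak $z_n=(p_n,t_n)$, by~\eqref{cost} and (L1) there is a point of $B_{\rho_n}(p_n)$ where $|\kappa|\ge c'/\rho_n$ at time $t_n-c\rho_n^2$. From it we find a peak $z_{n+1}$ with
$$Q_{\rho_{n+1}}(z_{n+1})\subseteq Q_{C\rho_n}(z_n)\,,\qquad t_{n+1}\le t_n-c\rho_n^2\,.$$
The intervals $(t_n-c\rho_n^2,t_n)$ are disjoint, so~\eqref{cost} and (b) give $c^2\sum\rho_n\le\eps_0$. For small $\eps_0$, all these cylinders therefore stay in $Q_{7/8}$, and the construction never stops. Then $\rho_n\to0$, which is impossible because $\kappa$ is bounded in $Q_{7/8}$.
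\end{proof}

\begin{cor}\label{circles}
There are arbitrarily small $r$ such that, for $t$ close to $T$, the network near $\partial B_r$ consists of a fixed number of arcs transversal to $\partial B_r$, with no junctions and with uniform smooth bounds. Every vanishing region converges to a point.
\end{cor}

\begin{proof}
Let $\Sigma\subseteq\overline B_{r_0/2}$ be the closed set of points near which $\kappa$ is unbounded as $t\to T$. By Theorem~\ref{epsreg}(b), at each of them $\int_{T-r^2}^T\int_{B_r(p)}\kappa^2\ge\eps_0r/2$ for all small $r$. Since $\int_{T-r^2}^T\int\kappa^2\to0$ as $r\to0$, the set $\Sigma$ is covered by $o(1/r)$ balls of radius $2r$. So it has zero length, and almost every circle $\partial B_r$ misses it. Near such a circle the junctions converge, and away from their limits the arcs converge smoothly. The first claim follows from Sard's theorem.

Two adjacent arcs crossing such a circle either have different limits there, or are ordered graphs up to time $T$. In the second case their distance stays bounded below by the Harnack inequality. So a vanishing region does not meet the circle for $t$ close to $T$. Taking as origin an accumulation point of the region gives the second claim.
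\end{proof}

From now on $r_0$ is so small that the regions vanishing at other points eventually stay outside $B_{r_0}$.

\section{Analysis of tangent flows}\label{sec:tan}

\begin{prop}\label{compact}
Let $(p_i,t_i)\to(0,T)$ with $t_i\le T$, let $\rho_i\to0$, and suppose that
$$\Theta(p_i,t_i;K\rho_i)-\Theta(p_i,t_i;\rho_i)\to0\qquad\text{for every }K>1\,.$$
Then on the networks $e^\sigma\rho_i^{-1}\bigl(\N_{t_i-\rho_i^2e^{-2\sigma}/2}-p_i\bigr)$, locally uniformly in space and in $\sigma\le0$, the curvature is bounded in $L^\infty\cap H^1$ and $\kappa+\langle p,\nu\rangle\to0$. A subsequence converges, locally in $C^2$ on each edge, to a limit $\S$ independent of $\sigma$.
\end{prop}

\begin{proof}
By~\eqref{mono}, $v=\kappa+\langle p,\nu\rangle$ tends to zero in $L^2$ on compact sets of space--time. Hence on cylinders of a small fixed radius $r$ we have $\iint\kappa^2\le Cr^3+o(1)$. Theorem~\ref{epsreg}(b) and Lemma~\ref{H1}(iii) give the bounds.

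If $|v|\ge b$ at some point, then by Lemmas~\ref{walk} and~\ref{H1}(ii) the local $L^2$--norm of $v$ is bounded below on a preceding time interval of fixed length. So $v\to0$ uniformly. Finally, $v$ is the normal velocity with respect to $\sigma$, and it controls the velocity of the junctions.
\end{proof}

We call $\S$ a {\em limit shrinker} and regard it as a finite graph. Its edges may be unbounded, may overlap, and may be {\em collapsed} to a point. A collapsed edge retains a direction and a curvature, and $\kappa=-\langle p,\nu\rangle$ holds on all edges. For $(p_i,t_i)=(0,T)$ the proposition applies to any $\rho_i\to0$ and all $\sigma\in\R$. We then call $\S$ the {\em tangent flow at the scales} $\rho_i$.

We say that $\S$ is a {\em cone} if it consists of halflines from the origin and all its vertices are at the origin. A {\em thin face} is the part of a face lying between two adjacent arcs with the same limit, extended as far as possible. It is {\em capped} at a point if its two sides are joined there by two collapsed edges, forming three corners.

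\begin{lem}\label{structure}
Let $\S$ be a limit shrinker.
\begin{itemize}
\item[(i)] Every edge on which $\kappa\ne0$ belongs to a loop of such edges that avoids the origin and winds around it. If there are no such edges, $\S$ is a cone. In any case, outside a large ball $\S$ consists of radial halflines.
\item[(ii)] A thin face covers either a line through the origin, or a halfline $\{xe:x\ge a\}$ with a cap at $ae$. If it covers the origin, $\S$ is a cone.
\item[(iii)] If two parts of the approximating networks, disjoint near a point $p$, both converge to sets through $p$, then near $p$ they are arcs without junctions and are separated by thin faces.
\end{itemize}
\end{lem}

\begin{proof}
(i) On each edge $\phi=\kappa e^{-|p|^2/2}$ is constant, and $\sum_i\phi^i=0$ at each vertex. An edge with $\phi\ne0$ is bounded, since $|\phi|e^{|p|^2/2}\le|p|$. By (L1) it has finite length, so it joins two vertices. Orient these edges so that $\phi>0$. Since $\phi$ is a flow without sources on a finite graph, each of them lies on an oriented loop. The loop is not a point, because by~\eqref{area} rescaled regions have area bounded below. Along it $p\wedge\tau=\kappa>0$, so the polar angle increases. Edges with $\phi=0$ are radial, and at a vertex other than the origin at most one edge is radial. This proves (i).

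(ii) and (iii). Take a small ball $B_r(p)$ in which all edges of $\S$ pass through $p$. Let $U$ be a component of the complement of an approximating network in this ball. Suppose that $U$ has $n$ corners and that $\partial U$ contains $j\ge1$ arcs of $\partial B_r(p)$, of total angle $\omega$. By Gauss--Bonnet,
\begin{equation}\label{GB}
2\pi=\omega+j\pi+n\pi/3+O(r)+o(1)\,.
\end{equation}
So either $j=2$, $n=0$, $\omega=O(r)$, or $j=1$, $n\le3$, $\omega=\pi-n\pi/3+O(r)$. Edges of $\S$ that are tangent at a point coincide near it, by uniqueness for the shrinker equation. This gives (iii). It also shows that a thin face continues until it is capped.

A thin face cannot be capped at both ends, as it would be a region with rescaled area tending to zero. So it is unbounded, hence radial. If it covers the origin, no loop can wind around the origin without crossing it, and $\S$ is a cone by (i).
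\end{proof}

Suppose that a face lies between two graphs $u^-<u^+$ and let $w=u^+-u^-$. Suppose also that the part to the left of the vertical chord at $x$ is closed off with three corners, and let $M(x,t)$ be its area. Then
\begin{equation}\label{heat}
w_t=(\beta w_x)_x\,,\qquad M_x=w\,,\qquad M_t=\arctan u^+_x-\arctan u^-_x=\beta M_{xx}\,,
\end{equation}
where $\beta\le1$ is the difference quotient of $\arctan$ between $u_x^-$ and $u_x^+$. The equation for $w$ does not require the face to be closed off.

\begin{defn}
A piece of a face is {\em $\delta$--narrow} if, after a rotation, it is of one of two forms. Either it is the set between two graphs over $[-7,7]$ of $C^2$--norm at most $\delta$, with no junctions on them. Or it is such a set over $[1/2,7]$, together with a closed--off part with three corners contained in $B_1\cap\{x\le1/2\}$.
\end{defn}

\begin{lem}\label{growth}
There are $\delta,\sigma_0>0$ such that, if a piece of a face of the rescaled flow of Proposition~\ref{compact} is $\delta$--narrow in fixed coordinates during a $\sigma$--interval of length $\sigma_0$, then its area in $B_2$ at least doubles. Consequently, a piece that is $\delta/2$--narrow along the sequence is part of a thin face of $\S$.
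\end{lem}

\begin{proof}
By~\eqref{heat}, the rescaled gap $f$ in the first case, and the rescaled area $g$ in the second, are positive solutions of
$$f_\sigma=(\beta f_x)_x-xf_x+f\,,\qquad g_\sigma=\beta g_{xx}-xg_x+2g\,,$$
with $\beta$ close to $1$ in $C^1$. For small $\delta$, the function $e^{\sigma/2}\cos(\pi x/8)$ is a subsolution of the first equation on $[-4,4]$.

The function $z=x^2-\frac12-\frac{x^4}{40}$ is positive on an interval with $[1,2]\Subset\{z>0,\,x>0\}\Subset(1/2,7)$. It satisfies $z\le9.5$ and $z''-xz'+2z\ge0.55$. So $e^{\sigma/20}z$ is a subsolution of the second equation on that interval.

After unit time, the Harnack inequality bounds $f$ or $g$ from below on these intervals by a fixed multiple of the initial area in $B_2$. The subsolutions then give the doubling. For the last claim, note that by Proposition~\ref{compact} the area changes by $o(1)$ on $[-\sigma_0,0]$, so it tends to zero.
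\end{proof}

\begin{prop}\label{tangent}
Every tangent flow $\S$ at $(0,T)$ is connected as a graph. Each of its thin faces covers a halfline $\{xe:x\ge a\}$ with $a>0$ and multiplicity exactly two. If there is a thin face, $\S$ has at least two bounded regions.
\end{prop}

\begin{proof}
{\em Step 1: either all tangent flows are cones, or none is.} The tangent flows form the limit set of a continuous, relatively compact curve of length measures, so they form a connected set. The cones are a closed subset.

Suppose that tangent flows $\S_j$ that are not cones converge to a cone $\S$. By Lemma~\ref{structure}(i), $\S_j$ has a bounded region whose closure contains the origin. We may assume that it comes from the same vanishing region $E$ for all $j$. Along a diagonal sequence of times, $E$ has bounded rescaled area, while the sectors of $\S$ have infinite area. So $E$ is a thin face of $\S$ covering the origin. Hence, for large $j$, a piece of $E$ is $\delta/2$--narrow along the sequence defining $\S_j$. By Lemma~\ref{growth} it is thin in $\S_j$, hence unbounded, a contradiction.

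{\em Step 2: no thin face covers the origin.} Otherwise, all tangent flows are cones, and some piece of a face is $o(1)$--narrow along a sequence of times. Suppose that it ceases to be $\delta/2$--narrow after each of these times, and take the first times at which this happens. In the corresponding tangent flow the piece is thin, by Lemma~\ref{growth}. As all vertices are at the origin, it is $o(1)$--narrow, a contradiction. So the piece stays narrow forever, and its area in $B_2$ doubles indefinitely, which is absurd. Thus $a>0$ for every thin face.

{\em Step 3.} Suppose that two thin faces share a side. Both are capped at the first junction of that side. This junction and the middle corners of the two caps are three corners of another face. By~\eqref{GB} this face is thin, and it points in the direction $-e$. So it covers the origin, against Step~2. Hence the multiplicity is two.

The two collapsed edges of a cap are not radial, while the third edge at its middle corner is. So they lie on a common loop as in Lemma~\ref{structure}(i). The thin face is outside this loop, so the third edge is inside. As there are no end--points, the loop encloses at least two regions.

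{\em Step 4.} By Lemma~\ref{structure}(iii), and because thin faces are capped, different components of $\S$ are disjoint sets. Their distance is attained, at points $p$ and $q$. These are not vertices, since by~\eqref{GB} the sectors at a vertex have angles at most $2\pi/3$. Minimality gives $\langle\kappa\nu(p)-\kappa\nu(q),p-q\rangle\ge0$. By the shrinker equation this says $-|p-q|^2\ge0$, a contradiction.
\end{proof}

A vanishing region has bounded rescaled area and at most five corners, so it has at most one cap. Thus, in a tangent flow, it either disappears at infinity, or converges to a bounded region, or is a single thin face.

\begin{lem}\label{Psi}
For some $r>0$ and $t$ close to $T$, there is an admissible function $\Psi$ on $\N_t\cap B_r$ with
$$\Psi_s=\lambda^2\kappa+\langle p,\nu\rangle\,,\qquad\Psi_t=\Psi_{ss}\,,\qquad|\Psi|\le C(|p|^2+\lambda^2)\,.$$
\end{lem}

\begin{proof}
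Take $r$ as in Corollary~\ref{circles}, so that $\N_t\cap B_r$ has fixed topology. Since $v=\lambda^2\kappa+\langle p,\nu\rangle$ is a Jacobi field, the form $v\ds+v_s\,\mathrm dt$ is closed in space--time and compatible with the junctions. Its period around a region $E$ is $\lambda^2(6-n)\pi/3-2|E_t|$, which is zero by (L2) and~\eqref{area}. Let $\Psi$ be a primitive.

If the network eventually avoids a neighborhood of the origin, the bound is clear from the maximum principle. Otherwise $\N_t$ meets $\overline B_\lambda$ for all $t$. By Propositions~\ref{compact} and~\ref{tangent}, any two points of $\N_t\cap\overline B_{2\lambda}$ are joined by a path of length at most $C\lambda$ on which $|v|\le C\lambda$. So $\Psi$ oscillates by at most $C\lambda^2$ on this set.

Moreover, this set contains an arc that stays at distance $c\lambda$ from the junctions for a time $c\lambda^2$. On it, $|\Psi_t|=|v_s|\le C$ by interior estimates. Summing a geometric series and subtracting a constant, we get $|\Psi|\le C\lambda^2$ on $\overline B_{2\lambda}$. On $\{2\lambda\le|p|\le r\}$ we compare $\pm\Psi$ with the solution $C(|p|^2-\lambda^2)$ of the heat equation.
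\end{proof}

\section{Behavior at singular times}\label{sec:sing}

\subsection{Away from the singular point}

\begin{lem}\label{double}
Let $d_i=|p_i|\to0$, $0\le T-t_i\ll d_i^2$, $\rho_i\ll d_i$ and $p_i/d_i\to e$. Then $\limsup\Theta(p_i,t_i;\rho_i)\le2$.

If the limit is $2$, the tangent flow at the scales $d_i$ has a thin face $E$ in the direction $e$. Moreover, there are $\delta_i\to0$ such that, for all $\rho\in[\rho_i,\delta_id_i]$, the set $\N_{t_i-\rho^2/2}\cap B_{7\rho}(p_i)$ consists of two arcs bounding $E$. These depend continuously on $\rho$ and, after rescaling, are $o(1)$--close to one line through $p_i$.
\end{lem}

\begin{proof}
If $\delta_i\to0$ slowly enough, then $\Theta(p_i,t_i;\delta_id_i)$ tends to the multiplicity of the halfline in the direction $e$ in that tangent flow. This is at most $2$, and the first claim follows from~\eqref{mono}.

If the limit is $2$, Proposition~\ref{compact} applies to every sequence of scales in $[\rho_i,\delta_id_i]$. At the largest scale the limit is a double line, and the piece of $E$ is $o(1)$--narrow. Decrease the scale as long as this piece is $\delta/2$--narrow. Along any sequence of such scales the piece is thin in the limit, by Lemma~\ref{growth}. By Lemma~\ref{structure}(ii) it covers a whole line. Since the density is $2$, the limit contains nothing else. So the piece remains $o(1)$--narrow down to the scale $\rho_i$.
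\end{proof}

At least five noncollapsed edges leave a cap, so the density there is at least $5/2$. The first claim of the lemma thus gives $a_0$ such that $a\le a_0$ for all thin faces of all tangent flows at the origin.

\begin{lem}\label{high}
If $(p_i,t_i)\to(0,T)$ and $\lambda(t_i)|\kappa(p_i,t_i)|\to+\infty$, then $|p_i|\gg\lambda(t_i)$ and $\Theta(p_i,t_i;\rho_i)\to2$ for some $\rho_i\ll\lambda(t_i)$.
\end{lem}

\begin{proof}
The first claim follows from Proposition~\ref{compact}. Since $\Theta$ is bounded and almost monotone, that proposition also applies at some scales with $1/|\kappa(p_i,t_i)|\ll\rho_i\ll\lambda(t_i)$. By~\eqref{area} the limit has no loops, so it is a cone. If it had at most three halflines, it would be a line or a standard triod, or empty. Theorem~\ref{INS} would then give $|\kappa(p_i,t_i)|\lesssim1/\rho_i$. So its density is at least $2$, and it is exactly $2$ by Lemma~\ref{double}.
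\end{proof}

\begin{lem}\label{anchor}
There is $R_0$ such that every region $E$ vanishing at the origin meets $B_{R_0\lambda(t)}$ for all $t$ close to $T$.
\end{lem}

\begin{proof}
We first show that $\dist(0,E_t)/\lambda$ and $\diam E_t/\lambda$ cannot both tend to infinity along a sequence of times. Suppose they do. Take an almost shortest path in $E_t$ between two points whose distance is almost $\diam E_t$. For $R\to+\infty$ slowly, it carries the centers of unboundedly many disjoint balls of radius $R\lambda$. One of them, $B_{R\lambda}(p)$, contains neither an end of the path nor a whole region, and $|E_t\cap B_{R\lambda}(p)|\ll\lambda^2$.

For $r<R\lambda$ outside a set of measure $o(\lambda)$, the set $E_t\cap\partial B_r(p)$ has length less than $r$. The two halves of the path then first meet it in different arcs, since otherwise the path could be shortened. These arcs have no common end, since otherwise the path would surround a region inside the ball. So $\partial B_r(p)$ meets the network at least four times, and $\Theta(p,T;\lambda)\ge2-o(1)$.

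By Lemma~\ref{double}, $E$ is the face between the two arcs, because the other two faces have area comparable to $\lambda^2$ in $B_{7\lambda}(p)$. So $E$ is a thin face at the scale $|p|$, and it meets $B_{|p|/2}(p)$ from the time when $\lambda=\delta_i|p|$ up to time $t$. At the beginning of this period it meets $B_{(a_0+1)\lambda}$, and at the end it does not. At the first time it fails to do so, it converges to a thin face with $a=a_0+1$, which is impossible.

Hence there is $R$ such that $\diam E_t\le R\lambda$ whenever $\dist(0,E_t)\ge R\lambda$ and $t$ is close to $T$. At such a time, take a cutoff $\varphi$ equal to one on $E_t$ and supported in a ball of radius $2R\lambda$. By~\eqref{energy} and the Cauchy--Schwarz inequality, $\int_E\varphi$ changes by at most $C\sqrt\eta\,\lambda^2$ in a time $\eta\lambda^2$. For small fixed $\eta$, the region thus still meets that ball. Summing a geometric series, $E$ moves by at most $C\lambda(t)$ after time $t$, as long as its distance from the origin is at least $R\lambda$. If $\dist(0,E_t)\ge(R+C)\lambda(t)$, it could never reach the origin.
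\end{proof}

In particular, a region vanishing at the origin appears in every tangent flow, and then no tangent flow is a cone. After reflection at an end--point no loop winds around the origin, so no region vanishes at an end--point.

Below, ``rescaling by $d_i$'' means dividing lengths by $d_i$ and times by $d_i^2$, with $T$ moved to $0$. When a thin face is being considered, we rotate so that $e=(1,0)$.

\begin{lem}\label{regular}
Rescale by $d_i\to0$ and let $\S$ be the tangent flow at these scales.
\begin{itemize}
\item[(i)] If a thin face of $\S$ is not a vanishing region, then near compact subsets of $\{xe:x>0\}$ the flows converge smoothly to two copies of this halfline, uniformly for $t<0$ near $0$.
\item[(ii)] Let $E$ vanish at the origin and suppose that $E_{t_i}\not\subseteq B_L$ at times $t_i\to0$. Then $E$ is a thin face of $\S$, and bounded sequences of points of $\overline E_{t_i}$ accumulate only on $\{xe:x\ge0\}$. The same smooth convergence holds near compact subsets of $\{xe:0<x<L\}$, for $t\le t_i$.
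\end{itemize}
\end{lem}

\begin{proof}
By comparison with shrinking discs, at times $t\to0$ the network lies, locally, within $o(1)$ of the halflines from the origin that contain the ends of $\S$. Fix a thin rectangle $\mathcal R=[\eta,L]\times[-\eta',\eta']$ around one of them. For $t\ge-\delta$, with $\delta$ small, the network stays away from its horizontal sides. By (L2) and Lemma~\ref{anchor}, it has no loops in $\mathcal R$.

We use the following observation. {\em Suppose that at times $t_i\to0$ almost every vertical segment of $\mathcal R$ meets the network at least twice. Then the halfline is double, and the convergence in the interior of $\mathcal R$ is smooth for $t\le t_i$.} Indeed, the multiplicity is at most two, so~\eqref{energy} gives
$$\int_{-\delta}^{t_i}\int\kappa^2\varphi\ds\,\mathrm dt\le C\delta+o(1)$$
for every cutoff $\varphi$ in $\mathcal R$, and it also shows that the multiplicity is two. Letting $\delta\to0$ and using Proposition~\ref{compact} for $t\le-\delta$, we can apply Theorem~\ref{epsreg}(b). Since speeds are then bounded, no junction and no other arc can enter. Higher derivatives are controlled by interior estimates for graphs.

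(ii) By Lemma~\ref{anchor}, $E_{t_i}$ contains a path from $B_\eta$ to $\partial B_L$. Since $|E_{t_i}|\to0$, the path runs along one halfline, and $E_{t_i}$ does not meet the horizontal sides of the corresponding rectangle. So the observation applies, and $E$ is the face between the two sheets. As $E$ gives only one thin face, the same argument applied to any other point of $E_{t_i}$ leads to the same halfline.

(i) Fix $x_1\in(\eta,L)$. Let $t_i^*\le0$ be the supremum of the times up to which the network near $x_1e$ consists of two graphs with $C^2$--norm at most $1$. Then $t_i^*\to0$. Until that time, the chord at $x_1$ cuts off on its left a part of the face with three corners and bounded area.

Suppose that, at one of these times, a vertical segment $\{x=x_2\}$ is transversal to the network and meets it at most once. The network between $x_1$ and $x_2$ is then a forest with at most three ends. So it is a single tree with at most one junction, which closes off the face on that side with at most one corner. Hence $x_2>x_1$, and the face is a region whose area before rescaling is $O(d_i^2)$. It must be a vanishing region, against the assumption. So the observation applies up to time $t_i^*$, and this forces $t_i^*=0$.
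\end{proof}

\subsection{The shape of a vanishing region}

\begin{lem}\label{short}
Let $A_i\to0$ and $0<-s_i\lesssim A_i$. Let $f_i$ be uniformly bounded admissible functions on the rescaled flows in $B_r(p_0)\times[s_i,0)$, with $(\partial_t-\partial_s^2)f_i\to0$ uniformly. Then $|f_i|\le\sup_{t=s_i}|f_i|+o(A_i)$ in $B_{r/2}(p_0)\times[s_i,0)$.
\end{lem}

\begin{proof}
Let $K=A_i^{-1/2}$. The function
$$\exp\Bigl(K\bigl(|p-p_0|^2+2(t-s_i)-r^2\bigr)+4K^2r^2(t-s_i)\Bigr)$$
is a supersolution. It is at least $1$ on $\partial B_r(p_0)$, and it is $O(e^{-Kr^2/2})=o(A_i)$ on $B_{r/2}(p_0)$. Apply the maximum principle.
\end{proof}

Fix a region $E$ vanishing at the origin. Let $\ell(t)=\sup_{E_t}|p|$. For small $d$, let $t(d)$ be the last time at which $\ell\ge d$, and put $A(d)=T-t(d)$. Let $h_a>0$ be the first eigenfunction associated with $\mu=\mu(a)$.

\begin{prop}\label{profile}
\begin{itemize}
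\item[(i)] There are $C,q,d_0>0$ such that $A(Kd)\le CK^qA(d)$ whenever $K\ge1$ and $Kd\le d_0$.
\item[(ii)] Suppose that $E$ is a thin face $\{xe:x\ge a\}$ of the tangent flow at the scales $d_i$, and rescale by $d_i$. Then $A_i=A(d_i)/d_i^2\to0$ and, along a subsequence,
$$M/A_i\to M_\infty=b\,\lambda^\mu h_a(x/\lambda)\,,\qquad b>0\,.$$
For each $L$, the convergence is smooth, locally in $\{a\lambda<x<L\}$, up to the time corresponding to $t(Ld_i)$. At that time $M/A_i\to b'x^\mu$ on $(0,L)$, with $b'>0$.
\end{itemize}
\end{prop}

\begin{proof}
Let $R_1=R_0+1$, and let $m(d)=|E_t\cap B_{R_1d}|$ at the time when $\lambda(t)=d$. It is positive by Lemma~\ref{anchor}. In rescaled variables we write $t(L)$ and $A(L)$ for the rescaled $t(Ld_i)$ and $A(Ld_i)$.

{\em Step 1.} We claim that, for small scales,
\begin{equation}\label{harnack}
m(Kd)\le CK^qm(d)\quad\text{for }K\ge2\,,\qquad m(d)\le CA(4R_1d)\,.
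\end{equation}
It is enough to check this along sequences $d_i\to0$ and for $K\in[2,4]$. Suppose first that $E$ converges to a bounded region. Then $m(Kd_i)\asymp d_i^2$ for each $K$. Also $A(Kd_i)\asymp d_i^2$, by~\eqref{area} and Lemma~\ref{regular}(ii).

Suppose now that $E$ is thin. Then $t(L)\to0$ for each $L$. By Lemma~\ref{regular}(ii), $M$ is a positive solution of~\eqref{heat} locally in $\{a\lambda<x<L,\ t\le t(L)\}$, with $\beta\to1$. The Harnack inequality gives the first estimate.

Next, let $X\ge R_1\lambda(t)$ and $t\le t(4X)$. Since $M$ increases in $x$, we can compare it on $[X,3X]$, at the times $t'\geq t$, with
$$M(X,t)\,e^{-\pi^2(t'-t)/4X^2}\cos\bigl(\pi(x-2X)/2X\bigr)\,.$$
This gives $M(X,t)\le CM(2X,t(4X))$. By~\eqref{area},
\begin{equation}\label{bound}
M(X,t)\le CA(4X)\,,
\end{equation}
with an absolute constant once $i$ is large. For $t\ge t(4X)$ the same bound follows directly from~\eqref{area}. This includes the second estimate in~\eqref{harnack}.

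{\em Step 2.} We prove (ii) assuming that $A(Kd_i)\le CK^qA(d_i)$ for $1\le K\le d_0/d_i$. By~\eqref{bound} and interior estimates, $M/A_i$ converges in the stated sense to a solution $M_\infty$ of the heat equation on $\{x>a\lambda\}$, with
$$0\le M_\infty\le C(1+x+\lambda)^q\,.$$

We check that $M_\infty$ vanishes on $x=a\lambda$. The two sides of $E$ are graphs for $x\ge x_*(t)$, where $x_*=a\lambda+o(1)$. The two short edges of the cap make angles close to $60$ degrees with the axis. Hence, at $x_*$,
$$M\le Cw^2=o(1)M_x\,.$$
Fix $t_1<0$ and a small $\eta>0$, and put $\xi=x-a\lambda+\eta$. The function $H=K(\sqrt\xi+(t-t_1)^2)$ is a strict supersolution for $0<\xi\le\xi_0$ and $t\in[t_1-1,t_1]$, if $\xi_0$ is small. For large $K$, independent of $\eta$, it exceeds $M/A_i$ at $\xi=\xi_0$ and at $t=t_1-1$. A first contact at $x_*$ would give $H\le o(1)H_x$, which is false for large $i$. Letting $\eta\to0$, we get $M_\infty(x,t_1)\le K\sqrt{x-a\lambda(t_1)}$.

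Now expand $M_\infty(\lambda\,\cdot,t)$ in the Dirichlet eigenfunctions on $(a,+\infty)$. The coefficient corresponding to an eigenvalue $\mu_j$ is a multiple of $\lambda^{\mu_j}$. By the growth bound as $\lambda\to+\infty$, only finitely many coefficients are nonzero. The highest mode dominates as $\lambda\to+\infty$, so it cannot change sign and must be the first. Thus $M_\infty=b\lambda^\mu h_a(x/\lambda)$ with $b\ge0$. By homogeneity $M_\infty(x,0)=b'x^\mu$, and $b'>0$ if $b>0$, by the strong maximum principle.

Suppose that $b=0$. At the time $s_i=t(3)$, which satisfies $-s_i\lesssim A_i$, the gap is $o(A_i)$ on $[1/4,2]$. Apply Lemma~\ref{short} to $y-u^-(x,s_i)$, noting that $u^-(\cdot,s_i)\to0$ smoothly. It shows that, near $[1/2,1]\times\{0\}$, the network afterwards stays within $o(A_i)$ of a fixed graph. So at time $t(1)$ the part of $E$ to the right of the chord at $x=1/2$ has area $o(A_i)$. The part to the left has area $M(1/2,t(1))=o(A_i)$. This contradicts $|E_{t(1)}|\ge\pi A_i/3$. Hence $b>0$.

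{\em Step 3.} Suppose that $A/m$ is unbounded as $d\to0$. Choose $d_i\to0$ with $A(d_i)/m(d_i)\to+\infty$ and $A(d)/m(d)\le2A(d_i)/m(d_i)$ for $d\in[d_i,d_0]$. By Step~1, $E$ is thin at the scales $d_i$. By~\eqref{harnack}, the assumption of Step~2 holds. Then $m(d_i)/A(d_i)\to b\,h_a(R_1)>0$, a contradiction. So $A\lesssim m$, and together with~\eqref{harnack} this gives (i) and
\begin{equation}\label{Am}
A(d)\asymp m(d)\,.
\end{equation}
Now (ii) follows from Step~2.
\end{proof}

\subsection{The tip of a thin region}

\begin{prop}\label{tip}
Let $d_i=|p_i|\to0$ and $p_i/d_i\to e$. Suppose that the vanishing region $E$ is a thin face $\{xe:x\ge a\}$ of the tangent flow at the scales $d_i$, and that $T-t_i\asymp A(d_i)$. Put $V_i=d_i/(\mu(a)(T-t_i))$. Then, on the flows $V_i(\N_{t_i+t/V_i^2}-p_i)$, the curvature is locally bounded in $L^\infty\cap H^1$ and
$$\kappa+\langle e,\nu\rangle\to0\qquad\text{locally uniformly in }\R^2\times\R\,.$$
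\end{prop}

\begin{proof}
Rescale by $d_i$, so that $p_i\to e=(1,0)$ and $V_i\asymp1/A_i$. By Proposition~\ref{profile}(ii), $A(L)\gtrsim M(L/2,t(L))\gtrsim L^\mu A_i$. So we can fix $L>2$ such that $s_i=t(L)<t_i-A_i$. By Proposition~\ref{profile}(i), $-s_i\lesssim A_i$.

At time $s_i$, the network near $e$ consists of two graphs $u^\pm\to0$, with tangent angles $\theta^\pm$. Let $\Psi^\pm(x)$ be the values on them of the function $\Psi$ of Lemma~\ref{Psi}, divided by $d_i^2$. This rescaled $\Psi$ is uniformly bounded near $e$. We have
$$\Psi^-_x=\lambda^2\theta^-_x+u^--xu^-_x\to0\qquad\text{smoothly.}$$
Integrate $\Psi_s=\lambda^2\kappa+\langle p,\nu\rangle$ from the lower to the upper sheet, along the boundary of the part of $E$ to the left of $x$. Since this part has three corners, we find
$$\Psi^+-\Psi^-=\lambda^2(\theta^+-\theta^-)+2M-xw\,.$$
By Proposition~\ref{profile}(ii),
$$(\Psi^+-\Psi^-)/A_i\to b'(2-\mu)x^\mu\,,\qquad w/A_i\to b'\mu x^{\mu-1}\,.$$

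Define the time--independent function
$$F(x,y)=\Psi^-(x)+\Bigl(\frac2\mu-1\Bigr)\bigl(y-u^-(x)\bigr)\,,$$
where $\Psi^-$ and $u^-$ are taken at time $s_i$. Then $DF\to(0,2/\mu-1)$ and $D^2F\to0$ uniformly near $e$. At time $s_i$, the difference $\Psi-F$ vanishes on the lower sheet and is $O(A_i|x-1|)+o(A_i)$ on the upper one. Apply Lemma~\ref{short} to $\Psi-F$ in $B_r(e)$, and let $r\to0$. We obtain
$$\Psi-F=o(A_i)\qquad\text{within distance $o(1)$ of $e$, for all $t\in[s_i,0)$.}$$

Let $\gamma$ be an arc of an edge, with length $|\gamma|=O(A_i)$, at distance $O(A_i)$ from $p_i$, at a time $t=t_i+O(A_i^2)$. On it $p=e+o(1)$ and $\mathrm dy=-\langle e,\nu\rangle\ds$. Therefore
$$\lambda^2\int_\gamma\kappa\ds=\int_\gamma\mathrm dF-\int_\gamma\langle p,\nu\rangle\ds+o(A_i)=-\frac2\mu\int_\gamma\langle e,\nu\rangle\ds+o(A_i)\,.$$
Moreover $2/(\mu\lambda^2)=(1+o(1))V_i$. After dilation by $V_i$, this says that $\int_\gamma(\kappa+\langle e,\nu\rangle)\ds\to0$, uniformly over arcs in compact sets of space--time. Theorem~\ref{epsreg}(a) and Lemma~\ref{H1}(iii) give the curvature bounds. Lemma~\ref{walk}, applied to $\kappa+\langle e,\nu\rangle$, gives the uniform convergence.
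\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
{\em Points where no region vanishes.} Suppose that the origin is such a point. By Lemma~\ref{structure} and Proposition~\ref{tangent}, its tangent flows are cones of multiplicity one. Rescale by $d_i\to0$. By Theorem~\ref{INS}, the convergence to the halflines is smooth up to time $0$ away from the origin. Thus $\kappa\to0$ on $Q_1\setminus Q_\delta$ for each $\delta>0$, while $\iint_{Q_\delta}\kappa^2\le C\delta$ by~\eqref{energy}. Theorem~\ref{epsreg}(b) applies for large $i$ and bounds the curvature near the origin up to time $T$. By compactness, this proves the first assertion.

Assume now that some region vanishes. It shrinks to a point by Corollary~\ref{circles}, and $D\gtrsim\lambda$ by~\eqref{area}. Proposition~\ref{profile}(i) gives $A(d)\gtrsim d^q$. Since $T-t\ge A(\ell(t))$, we get $D(t)\lesssim(T-t)^{1/q}$. It suffices to prove the other two inequalities along sequences $t_i\to T$.

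\medskip

{\em Upper bound.} Since $1/\lambda\lesssim D/(T-t)$, we only need to consider points $(p_i,t_i)\to(0,T)$ with $\lambda(t_i)|\kappa(p_i,t_i)|\to+\infty$. Let $d_i=|p_i|$. By Lemmas~\ref{high} and~\ref{double}, $p_i$ lies along a thin face $E$ of the tangent flow at the scales $d_i$. Moreover, $E$ meets $B_{\rho_i}(p_i)$ at the time $t_i'=t_i-\rho_i^2/2$, where $\rho_i\ll\lambda(t_i)\ll d_i$.

Since $|\kappa(p_i,t_i)|\gg1/d_i$, Lemma~\ref{regular} shows that $E$ is a vanishing region and that $t_i>t(2d_i)$. On the other hand $t_i'\le t(d_i/2)$. By Proposition~\ref{profile}(i), $T-t_i\asymp A(d_i)$. So Proposition~\ref{tip} applies, and
\begin{equation}\label{upper}
|\kappa(p_i,t_i)|\le(1+o(1))V_i\lesssim d_i/(T-t_i)\,.
\end{equation}
That proposition applies equally to all nearby points and times. It bounds the speed of the network by $Cd_i/(T-t_i)$ within distance $cd_i$ of $p_i$, during $[t_i',t_i]$. Since $t_i-t_i'\ll T-t_i$, the region $E$ is still within $o(d_i)$ of $p_i$ at time $t_i$. By Lemma~\ref{anchor}, $D(t_i)\gtrsim d_i$. With~\eqref{upper}, this is the upper bound.

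\medskip

{\em Lower bound.} If $D(t_i)\lesssim\lambda(t_i)$, a vanishing region has perimeter at most $C\lambda$ by (L1), and $\oint\kappa\ds\ge\pi/3$. So $\max|\kappa|\gtrsim1/\lambda\gtrsim D/(T-t)$.

If $D(t_i)\gg\lambda(t_i)$, let $E$ be a region with diameter $D(t_i)$, which we may assume vanishes at the origin. Let $p_i$ be a point of $\overline E_{t_i}$ farthest from the origin, so that $d_i=|p_i|\asymp D(t_i)$ by Lemma~\ref{anchor}. By Lemma~\ref{regular}(ii), $E$ is thin at the scales $d_i$, in the direction $e=\lim p_i/d_i$, and $t(2d_i)<t_i\le t(d_i)$. So Proposition~\ref{tip} applies.

Either $p_i$ is a junction, or the edge through it is orthogonal to $p_i$. In both cases some edge at $p_i$ has $|\langle e,\nu\rangle|\ge\sqrt3/2-o(1)$. Hence $\max|\kappa|\gtrsim V_i\gtrsim D(t_i)/(T-t_i)$, since $a\le a_0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{typeI}]
If the Type-I bound fails, $D/\lambda$ is unbounded by~\eqref{law}. By Lemma~\ref{regular}(ii), some vanishing region is a thin face of a tangent flow. That tangent flow does not have unit multiplicity. By Proposition~\ref{tangent} it has two bounded regions, so at least three regions vanish at that point.

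A region with $n\le5$ corners can vanish at time $T$ only if $T=3|E_0|/((6-n)\pi)$. It is therefore enough that these numbers be pairwise distinct. This condition is open. It is also dense, because the areas of the regions can be varied independently by deforming the edges away from the junctions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{typeII}]
Take $p_0=0$. The proof of the upper bound provides the region $E$, shows that Proposition~\ref{tip} applies, and gives $d_i\lesssim D(t_i)$. By the lower bound, $|\kappa(p_i,t_i)|\gtrsim V_i$. So the rescaled flows converge to a flow that is not flat and solves $\kappa=-\langle e,\nu\rangle$. It translates with velocity $-e$, and each of its edges is a piece of a grim reaper or is parallel to $e$. It has no loops, because $\lambda(t_i)V_i\to+\infty$.

Let $m_+$ be the number of its ends pointing in the direction $-e$, and $m_-$ the number pointing in the direction $e$. Its Gaussian ratios tend to $m_+$ at large scales, so $m_+\le2$ by Lemma~\ref{double}. On each component, the sum of the outward unit tangents at the ends equals $\int\kappa\nu\ds$. Taking the scalar product with $-e$, we get for that component
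$$m_+-m_-=\int\langle e,\nu\rangle^2\ds\,.$$
Thus every component has $m_+\ge1$, and a component that is not flat has $m_+>m_-$. As a tree has at least two ends, there is exactly one component, with $(m_+,m_-)=(2,0)$ or $(2,1)$.

In the first case it has no junction and is the grim reaper. In the second it has one junction. The edge going to infinity in the direction $e$ is straight, since both ends of a grim reaper point in the direction $-e$. The angle condition then determines the other two edges, and the limit is $\mathcal Y$.

Finally, apply Lemma~\ref{double} at scales $\rho_i\gg1/V_i$, with $\rho_iV_i\to+\infty$ slowly. It shows that the two ends in the direction $-e$ bound $E$. It also shows that a chord between them is obtained from a chord of the thin face without crossing any junction. So one side of the chord has the three corners of the cap, while the side closed off by the tip has none or one. Hence $E$ has three corners in the first case and four in the second.

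If $E$ is thin with the same $a$ in all tangent flows, Proposition~\ref{profile}(ii) gives $m(2d)/m(d)\to2^{\mu(a)}$ as $d\to0$. By~\eqref{Am}, $A(d)=d^{\mu(a)+o(1)}$. As in the proof of the lower bound, $T-t\asymp A(\ell(t))$ and $\diam E_t\asymp\ell(t)$. The last assertion follows.
\end{proof}

\end{document}
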